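\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OPT}{\mathrm{OPT}^*}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\oS}{\overline S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cle}{\sqsubseteq}

\title{Edge-disjoint paths in expanders and beyond:\\ an integral flow-cut theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multicommodity max-flow min-cut theorem says that demands among $k$ terminals can be routed fractionally if every cut is $C\log k$ times larger than the demand across it. We show that integral routing needs little or no additional slack.
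\begin{enumerate}
\item In an $\Omega(\log^4 n)$-edge-connected graph with $n$ vertices, the same condition guarantees edge-disjoint paths. This is optimal up to the constant $C$. It gives the optimal number of pairs that can be connected in expanders of any conductance and sufficiently large degree.
\item In every graph with $m$ edges, the maximum edge-disjoint paths problem has a $\log m\,(\log\log m)^{O(1)}$-approximation with constant congestion. With the same loss, which here is optimal up to the $\log\log m$ factors, one can connect arbitrary prescribed pairs from a well-linked set.
\end{enumerate}
Earlier results lose a large power of the logarithm. Our paths are found in randomised polynomial time, by a local search which keeps their union thin in every cut.
\end{abstract}

\section{Introduction}

Given a graph $G$ and pairs of vertices $(a_i,b_i)_{i\in[r]}$, when can the pairs be joined by edge-disjoint paths? A necessary condition is that no cut has fewer edges than the number of pairs it separates. Leighton and Rao~\cite{LR}, Linial, London and Rabinovich~\cite{LLR}, and Aumann and Rabani~\cite{AR} showed that this \emph{cut condition}, with a logarithmic factor to spare, is sufficient for a fractional routing. In this paper we ask how much more one has to pay for paths.

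\paragraph{Routing in expanders.} Suppose $G$ has $n$ vertices, $m$ edges and conductance $\phi$. The flow-cut theorem fractionally routes any $O(\phi m/\log n)$ pairs which are not too concentrated at single vertices. This is tight. Indeed, replace each vertex of a cubic expander by a clique of size $d\le\sqrt n$, and each edge by a $(\phi d)$-regular bipartite graph. The result has conductance $\Theta(\phi)$, and a path between a typical pair uses $\Omega(\log n)$ of the $O(\phi m)$ edges between cliques. A greedy search for paths stops well short of this bound. A shortest path can have $\log n/\phi$ edges, and some $\phi m$ edges can cut the graph in half, so counting edges only guarantees about $\phi^2m/\log n$ paths. To go further, one has to control how the paths meet each cut.

\paragraph{Previous results.} For strong expanders, a line of work started by Peleg and Upfal~\cite{PU} and Broder, Frieze and Upfal~\cite{BFU} led to Frieze's optimal bound of $\Theta(m/\log n)$ pairs~\cite{Frieze}. Alon and Capalbo~\cite{AC} obtained it online, and Dragani\'c and Nenadov~\cite{DN} online with removals. For general conductance, Buci\'c, He, Huang and Saranurak~\cite{BHHS} gave fast deterministic algorithms when each vertex lies in $O(\phi^3\delta/\log^3n)$ pairs, where $\delta$ is the minimum degree.

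In general graphs, edge-disjoint paths can fall behind flows by a factor of $\Omega(\sqrt n)$~\cite{GVY}. One therefore assumes some connectivity, or allows \emph{congestion} $c$, that is, up to $c$ paths through each edge. Rao and Zhou~\cite{RZ} gave a polylogarithmic approximation for the maximum number of routable pairs in $\Omega(\log^5n)$-edge-connected graphs. In arbitrary graphs, a polylogarithmic approximation was obtained by Andrews~\cite{Andrews} with congestion $(\log\log n)^{O(1)}$, by Chuzhoy~\cite{Chuzhoy} with congestion $14$, and by Chuzhoy and Li~\cite{CL} with congestion $2$. Chalermsook, Chuzhoy, Ene and Li~\cite{CCEL} routed all pairs with constant congestion, given polylogarithmic slack. These results go through an embedding of an expander, and the loss is large: the exponent of the logarithm in~\cite{Chuzhoy} exceeds $20$. On the other hand, for every constant congestion some positive power of $\log n$ has to be lost~\cite{ACGKTZ}.

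\paragraph{Our contribution.} We bring the exponent down to $1$ in the setting of Rao and Zhou, and to $1+o(1)$ in arbitrary graphs. Instead of embedding an expander, we make sure that the paths found so far use at most half of every cut. The flow-cut theorem then still applies to the unused edges, and supplies further paths. A matrix potential keeps track of all the cuts at once.

We state the results next. Section~\ref{sec:selector} describes \textsc{Path-Selector}, the procedure behind all of them. Section~\ref{sec:disjoint} applies it to moderately connected graphs, and Section~\ref{sec:general} to arbitrary graphs.

\subsection{Integral routing with logarithmic slack}

All paths promised below can be found in randomised polynomial time. Our first result is an integral flow-cut theorem.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Let $G$ be a $(C\log^4n)$-edge-connected graph with $n$ vertices, and let $(a_i,b_i)_{i\in[r]}$ be pairs which involve $k\ge2$ distinct vertices. If every cut has at least $C\log k$ times as many edges as the number of pairs it separates, then all the pairs can be connected by edge-disjoint paths.
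\end{thm}

By the example above, the factor $\log k$ is needed even for a fractional routing.

\begin{defn}[Conductance and well-linked sets]
Let $G(S)$ be the number of edges between $S\subseteq V(G)$ and its complement $\oS$, and let $\deg(S)$ be the sum of the degrees in $S$. We say that $G$ has \emph{conductance} at least $\phi$ if $G(S)\ge\phi\min\{\deg(S),\deg(\oS)\}$ for every $S$. A multiset $T$ of vertices is \emph{$\alpha$-well-linked} if $G(S)\ge\alpha\min\{|T\cap S|,|T\cap\oS|\}$ for every $S$.
\end{defn}

\begin{cor}\label{cor:exp}
There are constants $C,\varepsilon>0$ such that the following holds for every graph $G$ with $n$ vertices, $m$ edges, conductance at least $\phi$ and minimum degree at least $C\phi^{-1}\log^4n$.
\begin{enumerate}[(i)]
\item Any $r\le\varepsilon\phi m/\log n$ pairs, with each vertex $v$ in at most $\phi\deg(v)/4$ of them, can be connected by edge-disjoint paths.
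\item If $G$ is simple and $d$-regular, then edge-disjoint paths can be maintained online, with removals and without rerouting, as long as there are at most $\varepsilon\phi m\log(\phi d)/\log^2n$ of them and each vertex is an endpoint of at most $\varepsilon\phi d/\log n$.
\end{enumerate}
\end{cor}

The number of paths is optimal up to a constant factor in (i), and also in (ii) if $\phi d=n^{\Omega(1)}$.

Next, suppose we wish to connect as many of the given pairs as possible, where $a_i\ne b_i$. Let $\OPT$ be the maximum of $\sum x_i$ over all $x_i\in[0,1]$ such that $x_i$ units of flow can be sent from $a_i$ to $b_i$, simultaneously and within unit edge capacities. A routing with congestion $c$ connects at most $c\cdot\OPT$ pairs.

\begin{thm}\label{thm:approx}
There is a constant $C$ such that, in every graph with $m\ge16$ edges, at least
\[
\frac{\OPT}{\log m\,(\log\log m)^C}
\]
of the pairs can be connected with congestion at most $C$. If the graph is $(C\log^4n)$-edge-connected and the pairs involve $k$ vertices, then $\Omega(\OPT/\log k)$ of them can be connected by edge-disjoint paths.
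\end{thm}

\begin{thm}\label{thm:linked}
There is a constant $C$ with the following property. If $T$ is a $1$-well-linked multiset of size $k\le2m$ in a graph with $m\ge16$ edges, then any collection of at most $k/(\log m\,(\log\log m)^C)$ disjoint pairs from $T$ can be connected with congestion at most $C$.
\end{thm}

Bounded-degree expanders show that Theorem~\ref{thm:linked} is optimal up to the $\log\log m$ factors. We do not know whether these factors can be removed. Note also that our constant congestion is larger than the $2$ of~\cite{CL}, and that our loss in arbitrary graphs depends on $m$, whereas the loss in~\cite{Chuzhoy,CL} depends only on the number of pairs.

\subsection{Notation and tools}

Graphs are undirected and may have parallel edges. Logarithms are natural. A \emph{weighted graph} is a symmetric non-negative matrix $X$. We write $X(u,S)=\sum_{v\in S}X(u,v)$ and $X(S)=\sum_{u\in S}X(u,\oS)$. We write $X\cle Y$ if $X(S)\le Y(S)$ for every $S$. The Laplacian of $X$ is $L_X$, so $X(S)=\one_S^\top L_X\one_S$. For symmetric matrices, $\preceq$ is the positive semidefinite order, $\|\cdot\|$ is the operator norm, and $\langle A,B\rangle=\tr(AB)$.

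A \emph{request} is a probability distribution $\mu$ on ordered pairs of vertices. A path \emph{serves} $\mu$ if its endpoints form a pair in the support of $\mu$. We also view $\mu$ as a weighted graph, in which $\mu(S)$ is the probability that $S$ separates the pair. We use the following standard results.

\begin{enumerate}[(F1)]
\item\label{f:llr} (Flow-cut theorem, dual form~\cite{AR,LLR}.) Let $X$ be a connected graph with edge lengths $\ell\ge0$, and let $H\cle\kappa X$ have at most $k$ non-isolated vertices, where $k\ge2$. Then $\sum_{\{u,v\}}H(u,v)\operatorname{dist}_\ell(u,v)\le O(\kappa\log k)\sum_{e\in X}\ell(e)$.
\item\label{f:bern} (Matrix Bernstein inequality~\cite{Tropp}.) Let $B$ be a sum of independent random positive semidefinite matrices of order at most $N$ and norm at most $\theta$, with $\mathbb EB\preceq\kappa I$. Then $\Pr[\|B-\mathbb EB\|\ge\varepsilon\kappa]\le2N\exp(-\varepsilon^2\kappa/(3\theta))$ for $0<\varepsilon\le1$.
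\item\label{f:karger} (Karger~\cite{Karger}.) Sample the edges of a graph with at most $N$ vertices independently. If every cut has expected size at least a large constant times $\log N$, then with probability at least $1-N^{-2}$ every cut has at least half of its expected size.
\item\label{f:racke} (R\"acke~\cite{Racke}; see \cite[Section 15.2]{WS}.) Let $X$ be a connected weighted graph with at most $N$ vertices. In a tree $T$ on $V(X)$, give each edge $f$ the weight $X(S_f)$, where $S_f$ is a component of $T-f$. In polynomial time one can find a distribution on such trees with $\mathbb ET\cle O(\log N)X$.
\end{enumerate}

\section{Path-Selector: a procedure for choosing thin paths}\label{sec:selector}

The following lemma reduces routing to a problem about shortest paths. The point of condition $(\star)$ is that the new candidates may conflict with each other. The proof combines rerouting against an exponential potential, as in Shahrokhi and Matula~\cite{SM}, with matrix multiplicative weights~\cite{AK}.

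\begin{lem}\label{lem:selector}
Let $N\ge2$, and let $\cC_1,\dots,\cC_r$ be disjoint finite sets of \emph{candidates}, some pairs of which are in \emph{conflict}. Each candidate $P$ has a \emph{load} $A(P)\succeq0$ with $\|A(P)\|\le1/(100\log N)$, and all loads are matrices of the same order, at most $N$. A \emph{selection} is a conflict-free set $\cP$ with at most one candidate from each $\cC_i$. It is \emph{light} if $\sum_{P\in\cP}A(P)\preceq I$. Suppose that
\begin{itemize}
\item[$(\star)$] for every light selection $\cP$ and every $W\succeq0$ of trace $1$, there are $P_1'\in\cC_1,\dots,P_r'\in\cC_r$, none in conflict with a member of $\cP$, such that $\sum_i\langle W,A(P_i')\rangle\le1/20$.
\end{itemize}
Then there is a selection of size $r$, and it can be found with $O(r^2)$ uses of $(\star)$.
\end{lem}

\begin{proof}
Let $\theta=1/(100\log N)$ and $\eta=25\log N$. For the current selection $\cP$, initially empty, set
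\[
A=\sum_{P\in\cP}A(P),\qquad \Phi=\tr e^{\eta A},\qquad W=e^{\eta A}/\Phi.
\]
While $|\cP|<r$, \textsc{Path-Selector} obtains $P_1',\dots,P_r'$ from $(\star)$ and takes one of two steps.
\begin{itemize}
\item \textsc{Add}: If $\|A\|\le1/2$, add $P_i'$ for some $i$ with $\cP\cap\cC_i=\emptyset$.
\item \textsc{Swap}: Otherwise, choose $i$ and $P_i\in\cP\cap\cC_i$ maximising $\langle W,A(P_i)-3A(P_i')\rangle$, and replace $P_i$ by $P_i'$.
\end{itemize}

\paragraph{Invariant.} We maintain $\Phi\le e^\eta$, which implies that $\cP$ is light. This holds initially. After \textsc{Add} we have $\Phi\le Ne^{\eta(1/2+\theta)}\le e^\eta$. We now show that \textsc{Swap} decreases $\Phi$.

The eigenvalues of $W$ form a distribution with entropy $\log\Phi-\eta\langle W,A\rangle$, which is at most $\log N$. As $\log\Phi\ge\eta\|A\|>\eta/2$, we get $\langle W,A\rangle\ge1/2-1/25$. By $(\star)$, the chosen index satisfies $\langle W,A(P_i)-3A(P_i')\rangle\ge0.3/r$. Let $E=A(P_i')-A(P_i)$. Then $\|\eta E\|\le1/4$ and
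\[
E^2\preceq2A(P_i')^2+2A(P_i)^2\preceq2\theta\big(A(P_i')+A(P_i)\big),
\]
so
\[
e^{\eta E}\preceq I+\eta E+\eta^2E^2\preceq I-\tfrac\eta2\big(A(P_i)-3A(P_i')\big).
\]
By the Golden--Thompson inequality, the new potential is at most $\Phi\langle W,e^{\eta E}\rangle\le\Phi e^{-0.15\eta/r}$.

\paragraph{Complexity.} Since $1\le\Phi\le e^\eta$, there are at most $7r$ consecutive \textsc{Swap} steps. There are $r$ \textsc{Add} steps. The estimates have enough room for $W$ to be computed to inverse polynomial accuracy.
\end{proof}

To use the lemma we need loads which control cuts, and in which one edge is negligible. Normalising Laplacians by $L_G$ is not enough, since an edge of a highly connected graph can have large effective resistance. Following an idea of Anari and Oveis Gharan~\cite{AO}, we first add shortcuts. See~\cite{HO} for matrix concentration in the study of thin subgraphs, and~\cite{HaqiO} for a related use of tree approximations of cuts.

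\begin{lem}\label{lem:shortcut}
Let $X$ be a connected weighted graph with at most $N$ vertices, where $N\ge2$.
\begin{enumerate}[(a)]
\item If $X$ is a $\lambda$-edge-connected graph and $\lambda\ge2$, then there is a weighted graph $D\cle X$ such that $L_e\preceq O(\lambda^{-1}\log^2N)L_D$ for every edge $e$.
\item There is a weighted graph $D\cle X$ such that $L_Y\preceq O(\log^4N)L_D$ for every weighted graph $Y\cle X$.
\end{enumerate}
In both cases $D$ can be found in polynomial time.
\end{lem}

\begin{proof}
Let $s=\lceil\log_2N\rceil+1$. The \emph{shortcuts} of a path $v_0v_1\dots$ are the pairs $v_{i2^j}v_{(i+1)2^j}$ with $i,j\ge0$. Each edge of the path lies beneath at most $s$ shortcuts, and each subpath splits into at most $2s$ shortcuts. If a shortcut crosses a cut, then so does an edge beneath it.

(a) By the theorem of Nash-Williams and Tutte, $X$ has $\lfloor\lambda/2\rfloor$ edge-disjoint spanning trees. For each such tree $T$, listing the vertices in depth-first order gives a path $T'\cle2T$. Let $D_T$ consist of the shortcuts of $T'$, each with weight $1/(2s)$. Then $D_T\cle T$, and $L_e\preceq4s^2L_{D_T}$ by Cauchy--Schwarz. Take $D=\sum_TD_T$.

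(b) Let $T$ be a tree from \ref{f:racke}. The heavy path decomposition partitions its edges into paths, so that any path in $T$ shares edges with at most $2s$ of them. Let $D_T$ consist of the shortcuts of these paths, each weighted by the smallest weight of an edge beneath it. Then $D_T\cle sT$. Route every edge of $Y$ along $T$. An edge $f$ of $T$ carries $Y(S_f)\le X(S_f)$. Hence, after we split each route into at most $4s^2$ shortcuts, no shortcut carries more than its weight. Cauchy--Schwarz gives $L_Y\preceq4s^2L_{D_T}$. Take $D=\mathbb ED_T/(Cs\log N)$ for a large constant $C$.
\end{proof}

Once $X$ and $D$ are fixed, we put $M=L_X+L_D$ and write $[Y]=M^{-1/2}L_YM^{-1/2}$, inverting $M$ on the space orthogonal to the constant vectors. Then $[X]\preceq I$ and $[D]\preceq I$. Since $\one_S^\top M\one_S\le2X(S)$, for $\varepsilon\ge0$ we have
\begin{equation}\label{eq:transfer}
[Y]\preceq[Y']+\varepsilon I\quad\Longrightarrow\quad Y\cle Y'+2\varepsilon X.
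\end{equation}
The polylogarithmic factors in Lemma~\ref{lem:shortcut} do not appear in \eqref{eq:transfer}. They will affect only the connectivity we need, and not the slack.

\section{Disjoint paths via Path-Selector}\label{sec:disjoint}

In this section we prove Theorem~\ref{thm:main} in the following, slightly more general, form: \emph{if the requests $\mu_1,\dots,\mu_r$ involve $k$ vertices and $H=\sum\mu_i\cle G/g$, where $g=C\log k$, then they can be served by edge-disjoint paths.}

\paragraph{Pre-processing $G$.} Apply Lemma~\ref{lem:shortcut}(a) to $X=G$. Every edge $e$ then satisfies $\|[e]\|\le\rho$, where $\rho=O(1/(C\log^2n))$.

\paragraph{Candidates.} The load of a path $P$ is $A(P)=4[P]$. Let $\cC_i$ consist of the paths, labelled by $i$, which serve $\mu_i$ and have $\|A(P)\|\le1/(100\log n)$. Two paths conflict if they share an edge. By Lemma~\ref{lem:selector} with $N=n$, it suffices to verify $(\star)$.

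\paragraph{Finding new paths.} Fix a light selection and a matrix $W$, and let $F$ be the union of the selected paths. As $[F]\preceq I/4$, \eqref{eq:transfer} gives $F\cle G/2$.

As in Rao and Zhou~\cite{RZ}, we split the edges at random. Let $q=\lceil500\log n\rceil$, and assign each edge of $G\setminus F$ independently and uniformly to one of $G_1,\dots,G_q$. By \ref{f:bern}, we have
\[
\big\|q[G_j]-[G\setminus F]\big\|\le1/8\qquad\text{for all }j,
\]
except with probability $2nq\exp(-1/(192q\rho))$, which is less than $1/2$ if $C$ is large. Fix such a partition. First, $[G_j]\preceq\frac9{8q}I$, so every path in $G_j$ has a small enough load to be a candidate. Second, by \eqref{eq:transfer},
\[
qG_j(S)\ge G(S)-F(S)-G(S)/4\ge G(S)/4\qquad\text{for every }S.
\]
Thus $G_j$ is connected and $H\cle(4q/g)G_j$.

Give each edge the length $\ell(e)=4\langle W,[e]\rangle$, so that a path $P$ has length $\langle W,A(P)\rangle$. The total length of $G$ is at most $4$, hence some $G_j$ has total length at most $4/q$. Let $P_i'$ be a shortest path in this $G_j$ which serves $\mu_i$. These paths avoid $F$, and by \ref{f:llr},
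\[
\sum_i\langle W,A(P_i')\rangle\le O(\log k)\cdot\frac{4q}g\cdot\frac4q\le\frac1{20}
\]
if $C$ is large. This proves $(\star)$, and with it Theorem~\ref{thm:main}. \qed

\subsection{Consequences}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:approx}]
Let $x$ attain $\OPT$. Greedily form $\lfloor\OPT/(g+1)\rfloor$ disjoint classes of pairs, each of total $x$-value between $g$ and $g+1$. Each class defines a request, with probabilities proportional to $x$. As $x$ can be routed fractionally, the sum $H$ of these requests satisfies $H\cle G/g$. So we can connect one pair from each class. If there is no class, we connect a single pair.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The graph is $(C\log^4n)$-edge-connected. We choose $\varepsilon$ small, and then $C$ large.

(i) By \ref{f:karger}, we can split $G$ into $G_1$ and $G_2$, each containing at least a quarter of every cut. Place a token at each of the $2r$ endpoints, and let $b(v)=\lceil2r\deg(v)/m\rceil\le3\varepsilon\phi\deg(v)/\log n$. A set $S$ with $\deg(S)\le m$ holds at most $G_1(S)$ tokens, and any other set has $\sum_{v\in S}b(v)\ge2r$. By the max-flow min-cut theorem, the tokens can be moved along edge-disjoint paths in $G_1$ so that each $v$ receives at most $b(v)$ of them. A set $S$ now separates at most $12\varepsilon G_2(S)/\log n$ pairs of tokens, so Theorem~\ref{thm:main} connects them in $G_2$.

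(ii) Let $d'=2\lceil200\varepsilon\phi d/\log n\rceil\ge\log^3n$. By Hoeffding's inequality for a random circulant graph, there is a simple $d'$-regular graph $X$ on $V(G)$ whose non-trivial eigenvalues have absolute value at most $\lambda=O(\sqrt{d'\log n})$. As $X\cle\frac{d'}{\phi d}G$, Theorem~\ref{thm:main} represents the edges of $X$ by edge-disjoint paths in $G$. By \cite[Theorem 1.4]{DN}, one can maintain $\Omega(nd'\log(d'/\lambda)/\log n)$ edge-disjoint paths in $X$, online and with removals, as long as each vertex is an endpoint of fewer than $d'/200$ of them. Finally, $\log(d'/\lambda)=\Omega(\log(\phi d))$.
\end{proof}

\section{Constant congestion via Path-Selector}\label{sec:general}

A graph of bounded degree cannot be split into many connected spanning subgraphs. We first show that if small sets expand, then short random walks between a few sampled vertices can replace the edges in the previous proof. We then reduce arbitrary graphs to this case. Throughout, $N$ is sufficiently large, asymptotic notation refers to $N\to\infty$, and
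\[
K=\lceil\log^{20}N\rceil.
\]

\subsection{Graphs in which small sets expand}

We call a family of requests \emph{$g$-sparse} if, when one pair is drawn from each request, every vertex occurs at most $1/g$ times in expectation.

\begin{lem}\label{lem:local}
For every $a\ge1$ there is $b$ such that the following holds. Let $P\succeq0$ be a symmetric stochastic matrix on a set $V$ with $2K\le|V|\le N$, and suppose that
\begin{equation}\label{eq:local}
P(S)\ge\psi\min\{|S|,|\oS|,K\}\quad\text{for all }S,\qquad\text{where }\psi=(\log\log N)^{-a}.
\end{equation}
Let $g\ge\log N(\log\log N)^b$, and let $\mu_1,\dots,\mu_r$ be $g$-sparse requests with $\sum\mu_i\cle P/g$. Then the requests can be served by paths along positive entries of $P$, with every vertex on at most two of the paths.
\end{lem}

\begin{proof}
Let $t=2\lceil2\psi^{-2}\log K\rceil$, so that $t\to\infty$ and $t=(\log\log N)^{O(1)}$. Choose $b$ such that $g\ge t^7\log N$. Random walks always have transition matrix $P$. Put $Q=P^t$ and $R=P^{2t}$. As $0\preceq P\preceq I$, we have $L_P\preceq L_{P^j}\preceq jL_P$ for $j\ge1$. In particular, $P\cle R$.

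\begin{claim}\label{cl:spread}
For $j\ge t$, all entries of $P^j$ are at most $3/K$.
\end{claim}
\begin{proof}
This is the usual Cheeger argument. Let $x$ be a probability vector and $y=\max\{x-1/K,0\}$. The support of $y$ has size at most $K$. Applying \eqref{eq:local} to the level sets of $y$, and then Cauchy--Schwarz, gives
\[
\psi\|y\|^2\le\sum_{\{u,v\}}P(u,v)|y_u^2-y_v^2|\le\sqrt{2\|y\|^2\cdot y^\top L_Py}.
\]
Hence $x^\top L_Px\ge y^\top L_Py\ge\frac{\psi^2}2\|y\|^2\ge\frac{\psi^2}2(\|x\|^2-2/K)$. As $\|Px\|^2\le\|x\|^2-x^\top L_Px$, we get $\|Px\|^2-2/K\le(1-\psi^2/2)(\|x\|^2-2/K)$. So the rows of $P^{t/2}$ have squared norm at most $3/K$. This proves the claim for $j=t$, and entries of higher powers are averages of entries of $P^t$.
\end{proof}

\paragraph{Pre-processing.} Apply Lemma~\ref{lem:shortcut}(b) to $X=P$. For a vector $x\ge0$, the weighted graph $xx^\top$ has cuts $x(S)x(\oS)$. If $x$ has sum at most $1$ and entries at most $3/K$, then $xx^\top\cle\frac3{\psi K}P$ by \eqref{eq:local}, and so
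\begin{equation}\label{eq:small}
\|[xx^\top]\|\le\rho:=\log^{-15}N.
\end{equation}
Let $\Pi$ be the average of $P^t,P^{t+1},\dots,P^{5t}$. For $v\in V$, let $Y_v=xx^\top$, where $x$ is the column of $\Pi$ indexed by $v$. Write $Y_F=\sum_{v\in F}Y_v$. Then $\|[Y_v]\|\le\rho$ and $[Y_V]=[\Pi^2]\preceq10tI$. Moreover, for $t\le i,j\le5t$,
\begin{equation}\label{eq:Y}
\min\{P^i(v,S),P^j(v,\oS)\}\le5t\min\{\Pi(v,S),\Pi(v,\oS)\}\le10t\,Y_v(S).
\end{equation}
Draw a pair from $\mu_i$ and start a random walk of length $t$ at each of its two vertices. Let $h_i(v)$ be the expected number of visits to $v$. Since the requests are $g$-sparse, $\sum_ih_i(v)\le2t/g$ and $r\le N$.

\paragraph{Candidates.} A candidate for $\mu_i$ consists of two \emph{legs} and a \emph{core}. The legs are walks of length $t$ which start at the two vertices of a pair in the support of $\mu_i$. The core is a path joining the ends of the legs, and is empty if these ends coincide. Two candidates conflict if their cores share a vertex, or if a leg of one shares a vertex with a leg of the other. A selection of size $r$ gives the required paths, once its walks are shortened to paths.

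If the core has vertex set $F$ and the legs have vertex set $F^\circ$, then the load is the block diagonal matrix
\[
t^4[Y_F]\ \oplus\ \operatorname{diag}\big(100h_1(F^\circ),\dots,100h_r(F^\circ)\big).
\]
Its order is at most $2N$. We keep only the candidates whose load has norm at most $1/(100\log(2N))$. The second block always meets this bound, as its entries are $O(t^2/g)$.

It remains to verify $(\star)$. Fix a light selection and a matrix $W$. From now on, $F$ and $F^\circ$ are the sets of all vertices in the selected cores and legs, respectively. By lightness and \eqref{eq:transfer},
\begin{equation}\label{eq:light}
Y_F\cle2t^{-4}P\qquad\text{and}\qquad h_i(F^\circ)\le1/100\quad\text{for all }i.
\end{equation}

\paragraph{The selected cores do little damage.} Call $u$ \emph{dead} if $\sum_{j=0}^tP^j(u,F)>1/100$, and \emph{alive} otherwise. Let $\Delta\supseteq F$ be the set of dead vertices. Since $Y_v(\{u\})\ge\Pi(v,u)/2$, for every $u\in V$ we have
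\begin{equation}\label{eq:dead}
Q(u,\Delta)\le100\sum_{j=t}^{2t}P^j(u,F)\le500t\,\Pi(u,F)\le1000t\,Y_F(\{u\})\le1/100.
\end{equation}
For alive $u$ and $v$, let $\tilde Q(u,v)$ be the probability that a random walk of length $t$ from $u$ avoids $F$ and ends at $v$. All other entries of $\tilde Q$ are zero. Then $\tilde Q$ is symmetric and entrywise at most $Q$. Its alive rows sum to at least $0.98$, so the alive rows of $\tilde Q^2$ sum to at least $0.96$.

\begin{claim}\label{cl:damage}
Every set of alive vertices can be extended, by adding dead vertices, to a set $S$ with $\tilde Q^2(S)\ge R(S)/2$.
\end{claim}
\begin{proof}
Choose the extension which minimises $R(S)$. Call $u$ \emph{typical} if $R(u,\cdot)$ puts mass at least $1/2$ on the side of the cut containing $u$. By minimality, all dead vertices are typical. At most $4R(S)$ vertices are not typical.

Let $E=R-\tilde Q^2$, which is a weighted graph. Pairs with a non-typical vertex contribute at most $0.04\cdot4R(S)$ to $E(S)$. If $u\in S$ and $v\in\oS$ are typical, then $R(u,S)R(v,\oS)\ge1/4$. So such pairs contribute at most $4\cdot\one_S^\top RER\one_{\oS}$. Every walk counted by $E$ visits a dead vertex, hence
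\begin{align*}
\one_S^\top RER\one_{\oS}&\le\sum_{i=2t}^{4t}\sum_{u\in\Delta}P^i(u,S)P^{6t-i}(u,\oS)\\
&\le100\sum_{i=2t}^{4t}\sum_{j=0}^t\sum_{v\in F}\sum_{u\in V}P^j(v,u)P^i(u,S)P^{6t-i}(u,\oS).
\end{align*}
The innermost sum is at most $\min\{P^{i+j}(v,S),P^{6t-i+j}(v,\oS)\}$. By \eqref{eq:Y} and \eqref{eq:light}, the total is $O(t^3)Y_F(S)=O(1/t)R(S)$. Thus $E(S)\le R(S)/2$.
\end{proof}

\paragraph{Hubs.} For $u\in V$ and alive $v$, let $Q^\circ(u,v)$ be the probability that a random walk of length $t$ from $u$ avoids $F^\circ$ and ends at $v$. Set $Q^\circ(u,v)=0$ for dead $v$. Call $u$ \emph{good} if $Q^\circ(u,V)\ge3/4$. By \eqref{eq:dead}, a walk from any other vertex hits $F^\circ$ with probability at least $1/5$. By \eqref{eq:light}, both vertices of a pair drawn from $\mu_i$ are therefore good with probability at least $1/2$.

Make each alive vertex a \emph{hub} independently with probability $p=\log^{-4}N$, and let $Z$ be the set of hubs. With probability $1-o(1)$, the following hold.
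\begin{enumerate}[(P1)]
\item\label{p:deg} Every $u$ has $Q(u,Z)\le2p$. Every alive $u$ has $\tilde Q(u,Z)\ge p/2$. Every good $u$ has $Q^\circ(u,Z)\ge p/2$.
\item\label{p:cuts} For every $S\subseteq V$,
\[
\frac1p\sum_{z\in Z}\tilde Q(z,S)\tilde Q(z,\oS)\ge\tilde Q^2(S)-\frac{P(S)}4\qquad\text{and}\qquad\frac1p\sum_{z\in Z}Q(z,S)Q(z,\oS)\le2R(S).
\]
\item\label{p:load} $\sum_vf(v)[Y_v]\preceq40t^2I$, where $f(v)=\frac1p\sum_{j=0}^tP^j(v,Z)$.
\end{enumerate}
Each is an application of \ref{f:bern}, with one summand for each alive vertex $z$. In \ref{p:deg} the summands are scalars of size at most $3/K$, and we take a union bound over $u$. In \ref{p:cuts} a hub $z$ contributes $[xx^\top]/p$, where $x$ is its column of $\tilde Q$ or $Q$, and this has norm at most $\rho/p$ by \eqref{eq:small}. The first sum has expectation $[\tilde Q^2]$, and both expectations are at most $[R]\preceq2tI$. So both sums are within $1/8$ of their expectations, and we apply \eqref{eq:transfer}. In \ref{p:load} the summands have norm at most $2t\rho/p$, and the expectation is at most $(t+1)[Y_V]\preceq20t^2I$.

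\paragraph{New legs.} Suppose that $Z$ satisfies \ref{p:deg}--\ref{p:load}. For each $i$, draw a pair from $\mu_i$, conditioned on both vertices being good. From each of the two vertices take a random walk of length $t$, conditioned on avoiding $F^\circ$ and ending in $Z$. These are the new legs. By \ref{p:deg}, for each leg the conditioning multiplies the probability of any given walk by at most $4/p$.

In the inner product with $W$, a vertex $v$ of a leg costs $c(v)=100\sum_iw_ih_i(v)$, where the $w_i$ are the diagonal entries of the second block of $W$. Note that $\sum_vc(v)\le400t$. A given walk ends in $Z$ with probability at most $p$. Averaging over $Z$ as well, and counting zero if \ref{p:deg}--\ref{p:load} fail, the expected cost of all new legs is at most
\begin{equation}\label{eq:legs}
4\sum_vc(v)\sum_ih_i(v)=O(t^2/g)=o(1).
\end{equation}

Now fix $Z$. The distribution of the two ends of the $i$-th pair of legs is a request on $Z$. Let $H$ be the sum of these requests. Define a weighted graph $B$ on $Z$ by $B(z,z')=\tilde Q^2(z,z')/p^2$. By Claim~\ref{cl:spread}, its weights are at most $1$. The next claim brings us back to the setting of Section~\ref{sec:disjoint}.

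\begin{claim}\label{cl:hubs}
Every non-empty $U\subsetneq Z$ satisfies $B(U)\ge1/(12p)$ and $H(U)\le400B(U)/g$.
\end{claim}
\begin{proof}
Take the alive vertices $v$ with $\tilde Q(v,U)\ge\tilde Q(v,Z\setminus U)$, and extend them to a set $S$ by Claim~\ref{cl:damage}. For a hub $z$, let $S_z=\oS$ if $z\in U$, and $S_z=S$ otherwise. By \ref{p:deg},
\begin{equation}\label{eq:B}
B(U)=\frac1{p^2}\sum_v\tilde Q(v,U)\tilde Q(v,Z\setminus U)\ge\frac1{4p}\sum_v\min\{\tilde Q(v,U),\tilde Q(v,Z\setminus U)\}=\frac1{4p}\sum_{z\in Z}\tilde Q(z,S_z).
\end{equation}
As $\tilde Q(z,S_z)\ge\tilde Q(z,S)\tilde Q(z,\oS)$, \ref{p:cuts} gives $4B(U)\ge R(S)/2-P(S)/4$. Hence
\begin{equation}\label{eq:RB}
P(S)\le R(S)\le16B(U).
\end{equation}
If some hub has $\tilde Q(z,S_z)\ge1/3$, then $B(U)\ge1/(12p)$ by \eqref{eq:B}. Otherwise, the row of a hub in $U$ has mass at least $1/2$ on $S$, and the row of a hub outside $U$ has mass at least $1/2$ on $\oS$. Then $|S|,|\oS|\ge K/6$ by Claim~\ref{cl:spread}, and $B(U)\ge\psi K/96\ge1/p$ by \eqref{eq:local} and \eqref{eq:RB}.

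If $U$ separates the ends of two legs, then either $S$ separates their starting points, or one of the legs ends at a hub $z$ and starts in $S_z$. As the requests are $g$-sparse,
\[
H(U)\le\frac{2P(S)}g+\frac4{gp}\sum_{z\in Z}Q(z,S_z).
\]
We have $Q(z,S_z)\le2Q(z,S)Q(z,\oS)+3\tilde Q(z,S_z)$. Indeed, the first term suffices if $Q(z,S_z)\le1/2$, and otherwise $\tilde Q(z,S_z)\ge0.48$. By \ref{p:cuts}, \eqref{eq:B} and \eqref{eq:RB}, we conclude that $gH(U)\le2P(S)+16R(S)+48B(U)\le400B(U)$.
\end{proof}

\paragraph{New cores.} Let $\sigma=\log^{-2}N$. Independently of the legs, form a graph $J$ on $Z$ by including each pair $e=zz'$ independently with probability $\sigma B(z,z')$. For each included pair, choose one of the walks of length $2t$ counted by $\tilde Q^2(z,z')$, in proportion to its probability, and let $\omega_e$ be its vertex set. By Claim~\ref{cl:hubs} and \ref{f:karger}, with probability $1-o(1)$ we have $\sigma B/2\cle J$. Then $J$ is connected and $H\cle\frac{800}{g\sigma}J$.

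By \ref{p:deg}, $P^j(v,Z)\le2p$ for all $j\ge t$. So the expected number of sets $\omega_e$ containing $v$ is at most
\[
\frac\sigma{p^2}\sum_{j=0}^{2t}P^j(v,Z)P^{2t-j}(v,Z)\le4\sigma f(v).
\]
Each $[Y_{\omega_e}]$ has norm at most $3t\rho$. By \ref{p:load} and \ref{f:bern}, with probability $1-o(1)$,
\begin{equation}\label{eq:J}
\sum_{e\in J}t^4[Y_{\omega_e}]\preceq320\sigma t^6I.
\end{equation}
Give $e\in J$ the length $\langle W_1,t^4[Y_{\omega_e}]\rangle$, where $W_1$ is the first diagonal block of $W$. Join the ends of each pair of legs by a shortest path in $J$, replace its edges by their walks, and shorten the result to a path. This is the new core, and it avoids $F$. By \eqref{eq:J} its load has norm $O(\sigma t^6)=o(1/\log N)$, so we have obtained a candidate. By \ref{f:llr} and \eqref{eq:J}, the total cost of the cores, averaged over the legs, is at most
\[
O(\log N)\cdot\frac{800}{g\sigma}\cdot320\sigma t^6=O(1/t)=o(1).
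\]
Together with \eqref{eq:legs} and Markov's inequality, this shows that the new candidates satisfy $(\star)$ with probability $1-o(1)$.
\end{proof}

\subsection{Arbitrary graphs}

To make small sets expand, we contract well-linked clusters with small boundary, as Andrews~\cite{Andrews} and Chuzhoy~\cite{Chuzhoy} do. Inside a cluster we use the following theorem. We apply it only with $k\le K^2$, so its loss is a power of $\log\log N$.

\begin{thm}[Chuzhoy~\cite{Chuzhoy}; see also~\cite{CCEL}]\label{thm:chuzhoy}
Let $T$ be an $\alpha$-well-linked multiset of $k$ vertices of a graph, where $\alpha\le1$. Then $T$ can be partitioned into \emph{groups} of size at most $(2+\log k)^{O(1)}/\alpha$, so that any collection of pairs from $T$ with at most one endpoint in each group can be connected with constant congestion. The groups and the paths can be found in randomised polynomial time.
\end{thm}

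Multisets reduce to sets by attaching a pendant vertex for each terminal. The conclusion extends, with a larger constant, to collections with at most four endpoints in each group. This is trivial if there is only one group. Otherwise, order the groups cyclically, and replace each pair inside a group by two pairs through a terminal of the next group. The pairs now form a loopless multigraph of bounded degree on the groups, which splits into $O(1)$ matchings.

\begin{lem}\label{lem:general}
For every $a\ge1$ there is $b$ such that the following holds. Let $G$ be a connected graph and $T$ a multiset of \emph{terminals}, with $2|E(G)|+|T|\le N$ and
\begin{equation}\label{eq:T}
G(S)\ge\alpha\min\{|T\cap S|,|T\cap\oS|,K\}\quad\text{for all }S,\qquad\text{where }\alpha=(\log\log N)^{-a}.
\end{equation}
Let $g=\log N(\log\log N)^b$. Let $\mu_1,\dots,\mu_r$ be $g$-sparse requests on $T$, where copies of a vertex count as different terminals, with $\sum\mu_i\cle G/g$. Then the requests can be served with constant congestion, so that each terminal is an endpoint of at most two paths.
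\end{lem}

\begin{proof}
The \emph{ports} of a set $S$ are the terminals in $S$ and the ends in $S$ of the edges leaving $S$. They form a multiset $\partial S$ of size $|T\cap S|+G(S)$. Let $\gamma=1/\log(K^2)$. Call $S$ a \emph{cluster} if it is a single vertex, or if $|\partial S|\le K^2$ and $\partial S$ is $(\gamma/16)$-well-linked in $G[S]$.

\begin{claim}\label{cl:clusters}
Every set $S$ with $|\partial S|\le K^2$ can be partitioned into clusters with at most $3|\partial S|$ ports in total.
\end{claim}
\begin{proof}
While some part is not a cluster, split it along a violating cut. If the two sides have $x\le y$ of the old ports, then the cut has $c<\gamma x/16$ edges, so neither new part has more ports than the old one. Let $f(u)=u^{1+\gamma}$. Then $f'\le3$ on $[0,K^2]$, and
\[
f(x+y)-f(x)-f(y)\ge(2^\gamma-1)x\ge6c.
\]
So $f(x+c)+f(y+c)\le f(x+y)$. The final number of ports is at most $f(|\partial S|)\le3|\partial S|$.
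\end{proof}

\paragraph{Pre-processing $G$.} Partition $V(G)$ into clusters with the smallest total number of ports. This number is at most $N$. For a union $S$ of these clusters, let $w(S)$ be the total number of their ports. We claim that
\begin{equation}\label{eq:contracted}
G(S)\ge\tfrac\alpha6\min\{w(S),w(\oS),K\}.
\end{equation}
Suppose not, and assume $|T\cap S|\le|T\cap\oS|$. Then $G(S)<\alpha K$, so \eqref{eq:T} gives $|\partial S|\le2G(S)/\alpha<2K$. Hence $w(S)>6G(S)/\alpha\ge3|\partial S|$, and Claim~\ref{cl:clusters} gives a better partition.

Divide the ports of each cluster into groups of size at most $z=(\log\log N)^{O(1)}$, using Theorem~\ref{thm:chuzhoy}. In a single-vertex cluster, each port is its own group. Let $V$ be the set of all groups.

Suppose first that $|V|<2K$. Then $|T|\le2Kz$, so $T$ is $(\alpha/z)$-well-linked, and we apply Theorem~\ref{thm:chuzhoy} to $T$ itself. It gives groups of size at most $z'=(\log\log N)^{O(1)}$. Draw a pair from each request independently. For fixed $i$, the probabilities that the $i$-th and $j$-th pairs meet a common group sum, over $j\ne i$, to at most $2z'/g=o(1)$. By the asymmetric local lemma (see~\cite{MT}), all these events can be avoided, and we are done. From now on, $|V|\ge2K$.

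\paragraph{A random walk on the groups.} Join the two ports of each edge between clusters with weight $1$. In a cluster with $x$ ports, join every two ports with weight $1/x$. Contracting the groups gives a weighted graph $\Gamma$ on $V$ with degrees at most $2z$. So $P=I-L_\Gamma/(4z)$ is symmetric, stochastic and positive semidefinite, and $P(U)=\Gamma(U)/(4z)$.

Given $U\subseteq V$, let $S$ be the union of the clusters which have at least half of their ports in groups from $U$. Call a port \emph{misplaced} if exactly one of the following holds: its group is in $U$, or its cluster is in $S$. Let $d$ be the number of misplaced ports. Pairs inside clusters contribute at least $d/2$ to $\Gamma(U)$, and edges between clusters contribute at least $G(S)-d$. Therefore $d\le2\Gamma(U)$ and $G(S)\le2\Gamma(U)$. By \eqref{eq:contracted},
\[
\min\{|U|,|V\setminus U|,K\}\le d+6G(S)/\alpha\le(56z/\alpha)P(U).
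\]
Replace each terminal by its group. The resulting requests are $(g/z)$-sparse, and their total weight across $U$ is at most $(G(S)+d)/g\le16zP(U)/g$. If $b$ is large enough, Lemma~\ref{lem:local} serves them by paths in $\Gamma$, with each group on at most two paths.

\paragraph{Back to $G$.} Each such path specifies two terminals, a sequence of edges between clusters, and the pairs of ports which remain to be joined inside clusters. An edge between clusters is used at most twice. Each group contains at most four endpoints of the remaining pairs, so these can be joined inside their clusters with constant congestion.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:approx} and~\ref{thm:linked}}

Let $N$ be the larger of $4m$ and a sufficiently large constant, and take $g$ from Lemma~\ref{lem:general} with $a=3$. We use a standard device. Suppose items of weight at most $s$, and of total weight at least $s$, are placed on the vertices of a connected graph. Walk around a spanning tree and cut the walk greedily into \emph{segments}. This partitions the items into \emph{bunches} of weight between $s$ and $3s$. Each bunch lies on its own segment, and each edge lies on at most two segments.

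\begin{proof}[Proof of Theorem~\ref{thm:linked}]
We work in the component containing $T$, and show that any $1\le r\le k/(6g)$ disjoint pairs can be connected. Partition $T$ into bunches of size between $g$ and $3g$, and pick representatives of $2r$ bunches. As $T$ is $1$-well-linked, the max-flow min-cut theorem gives edge-disjoint paths which match the $2r$ endpoints to the representatives. Let $\mu_i$ be uniform on the product of the two bunches matched to the $i$-th pair. These requests are $g$-sparse, so
\[
\sum_i\mu_i(S)\le\min\{|T\cap S|,|T\cap\oS|\}/g\le G(S)/g.
\]
Serve them by Lemma~\ref{lem:general}, and extend the paths along the segments and the matching paths.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:approx}]
Let $x$ attain $\OPT$, and note that $\OPT\le m$. Place an item of weight $x_i$ at each of $a_i$ and $b_i$, and let $\pi(S)$ be the weight of the items in $S$. We use a truncated form of the well-linked decomposition of Chekuri, Khanna and Shepherd~\cite{CKS}. Let $\beta=1/(10\log K)$. As long as some connected component has a partition $(S_1,S_2)$ with $\pi(S_1)\le\pi(S_2)$ and fewer than $\beta\min\{\pi(S_1),K\}$ edges across, delete these edges.

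At most $2\OPT/K$ steps have $\pi(S_1)\ge K$, and together they delete at most $2\beta\OPT$ edges. In any other step we have $1\le\pi(S_1)<K$, and we charge $\beta$ per unit of weight in $S_1$. An item is charged at most $\log_2K+1$ times. In total we delete at most $2\beta(\log_2K+2)\OPT\le\OPT/2$ edges. Discarding the flow through them leaves a solution $x'\le x$ of value at least $\OPT/2$.

It suffices to connect $\Omega(y/g)$ pairs in each final component $G'$ in which $x'$ has value $y>0$. If $y<7g+1$, one pair is enough. Otherwise, partition the items in $G'$ into bunches of weight between $1$ and $3$, and let $T$ contain one terminal on the segment of each bunch. A set $S\subseteq V(G')$ is crossed by at most $2G'(S)$ segments. Hence $|T\cap S|\le\pi(S)+2G'(S)$, and likewise for its complement in $G'$. Thus
\[
\min\{|T\cap S|,|T\setminus S|,K\}\le(1/\beta+2)G'(S),
\]
which gives \eqref{eq:T}.

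Replace the endpoints of each pair by the terminals of their bunches. With respect to $x'$, each terminal carries weight at most $3$, and the pairs separated by $S$ weigh at most $G'(S)+3\cdot2G'(S)=7G'(S)$. Form $\lfloor y/(7g+1)\rfloor$ disjoint classes of pairs, each of $x'$-value between $7g$ and $7g+1$. Each class defines a request on $T$, with probabilities proportional to $x'$. These requests satisfy the assumptions of Lemma~\ref{lem:general}. Extending its paths along the segments, we connect one original pair from each class with constant congestion.
\end{proof}

\paragraph{Complexity.} The conditioned walks in Lemma~\ref{lem:local} can be sampled by dynamic programming, and the outcome can be tested against $(\star)$. The local lemma is algorithmic~\cite{MT}. It remains to find the cuts used in Claim~\ref{cl:clusters}, in \eqref{eq:contracted}, and in the last proof. Each time we have a graph $G$ and vertex weights $w$, and we look for a set $S$ with
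\begin{equation}\label{eq:violate}
G(S)<\tau\min\{w(S),w(\oS),K'\},
\end{equation}
where $\tau\le1$ and $K'\in\{K,K^2\}$.

Anand, Lee, Li and Saranurak \cite[Theorem 1.1 and the remark after it]{ALLS} proved the following for graphs with $n$ vertices. If a set of size $s\le n/2$ is left by at most $\varphi s\le K'$ edges, then in polynomial time one can find a non-empty set $S$ with $|S|\le\min\{O(s),n/2\}$ and $G(S)=O(\varphi\log K')|S|$. Weights are simulated by attaching to each vertex $v$ a number of leaves equal to a large polynomial multiple of $w(v)$. For the weights $\pi$, we first round the flow on each path down to a multiple of an inverse polynomial, losing at most half of its value.

Try every possible weight $s$ of the lighter side, with $\varphi=\tau'\min\{s,K'\}/s$, where $\tau'=\tau/(C\log K')$ for a large constant $C$. We either find a set satisfying \eqref{eq:violate}, or learn that none exists with $\tau'$ in place of $\tau$. In particular, in Lemma~\ref{lem:general} we start from single-vertex clusters and improve the partition as long as a set violating \eqref{eq:contracted} is found in the contracted graph, which happens at most $N$ times. Each of the three guarantees becomes weaker by a factor of $O(\log\log N)$. This changes only the exponent of $\log\log m$ in Theorems~\ref{thm:approx} and~\ref{thm:linked}.

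\end{document}
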